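\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\capy{cap}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Orthogonal polynomials for self-similar measures]
{Strong Asymptotics of Orthogonal Polynomials for Self-Similar Measures and Their Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong asymptotics for polynomials orthogonal with respect to self-similar measures of dimension $1<d\le2$ whose support has a quasicircle as its outer boundary. If $\Phi$ is the exterior conformal map, then in the non-lattice case
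$p_n(z)\sim\kappa\,n^{(d-1)/2}\Phi(z)^n\Phi'(z)^{d/2}$.
This formula interpolates between those of Szeg\H{o} and Carleman. It holds for Hausdorff measure on the Koch snowflake curve, which is singular with respect to equilibrium measure. It also holds for area measure inside that curve, with a constant strictly larger than Carleman's. For Julia quasicircles of polynomials and for the Sierpi\'nski gasket and carpet, a factor periodic in $\log n$ replaces $\kappa$. A perturbation of the measure contributes only the Szeg\H{o} function of its boundary density.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finite positive Borel measure whose support $S\subset\C$ is compact and infinite, and let
$$
p_n(\mu,z)=\gamma_n(\mu)z^n+\cdots,\qquad \gamma_n(\mu)>0,
$$
be its orthonormal polynomials. We write $\Omega$ for the component of $\overline\C\setminus S$ containing $\infty$. We assume throughout that $\Gamma:=\partial\Omega$ is a quasicircle, with interior $G$. Let $\Phi$ map $\Omega$ conformally onto the exterior of the unit disk, with $\Phi(\infty)=\infty$ and $\Phi'(\infty)>0$, and let $\omega$ be the equilibrium measure of $\Gamma$. Hardy spaces and outer functions in $\Omega$ are defined by means of $\Phi$. If $\log w\in L^1(\omega)$, the \emph{Szeg\H{o} function} $D(w,\cdot)$ is the outer function with $|D|^2=w$ on $\Gamma$ and $D(w,\infty)>0$.

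For analytic $\Gamma$, the theorems of Szeg\H{o} and Carleman (see \cite[Chapter XVI]{Sz} and \cite{Su}) give, for $z\in\Omega$,
\begin{equation}\label{classical}
p_n(z)\sim\frac1{\sqrt{2\pi}}\,\Phi(z)^n\Phi'(z)^{1/2}
\qquad\text{and}\qquad
p_n(z)\sim\sqrt{\frac n\pi}\,\Phi(z)^n\Phi'(z).
\end{equation}
The first formula is for arclength on $\Gamma$ and the second is for area measure $A|_G$. Saff and Stylianopoulos \cite{SS}, extending \cite{SSST}, showed that exterior asymptotics pass from a measure $\mu_1$ to any $\mu_0\ge\mu_1$ with $\|p_n(\mu_1,\cdot)\|_{L^2(\mu_0-\mu_1)}\to0$. They call such a perturbation polynomially small (PS). To get a formula from their theorem one needs a reference measure $\mu_1$ whose asymptotics are known. The classical theory supplies none when the shore $\Gamma$ is fractal, or when the island has lakes at every scale near the shore. We find the formula that replaces \eqref{classical} in these situations, under an assumption of self-similarity.

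We consider measures supported on $\overline G$ such that, for some $c,C>0$,
\begin{equation}\label{reg}
cr^d\le\mu(B(z,r))\le Cr^d,\qquad z\in\Gamma,\quad 0<r\le1,
\end{equation}
where $B(z,r)$ is the open disk with center $z$ and radius $r$. A \emph{symmetry} of $\mu$ is a univalent analytic map $T$ on an open set $O\subset\C$ such that
$$
T^{-1}(\Omega)=O\cap\Omega,\qquad \mu(T(E))=\int_E|T'|^d\,d\mu\quad\text{for all Borel sets }E\subset O.
$$
Restrictions, inverses and compositions of symmetries are symmetries.

\begin{definition}\label{def:ss}
Let $1<d\le2$. A measure $\mu_1$ on $\overline G$ is \textbf{self-similar of dimension $d$} if the following hold:
\begin{itemize}
\item[(a)] it satisfies \eqref{reg}, and the upper bound there is valid for all $z\in\C$;
\item[(b)] there are a disk $B$ with center $z_*\in\Gamma$ and a constant $c>0$ such that every disk $B(z,r)$, $z\in\Gamma$, $0<r\le1$, contains $T(B)$ for some symmetry $T$ on $B$ with $|T'(z_*)|\ge cr$.
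\end{itemize}
\end{definition}

\begin{definition}\label{def:pert}
A measure $\mu_0$ on $\overline G$ is a \textbf{perturbation of $\mu_1$ with boundary density $w$} if it satisfies \eqref{reg} and, for $\omega$-almost every $z\in\Gamma$,
$$
|\mu_0-w(z)\mu_1|\,(B(z,r))=o(r^d),\qquad r\to0.
$$
\end{definition}

By \eqref{reg}, such a $w$ lies between two positive constants.

\subsection{Some examples}\label{sec:ex}
Below, $\mathcal H^d$ denotes $d$-dimensional Hausdorff measure.

\begin{itemize}
\item[(i)] Let $\Gamma$ be the Koch snowflake curve. Then $\mathcal H^d|_\Gamma$ is self-similar of dimension $d=\log4/\log3$, and $A|_G$ is self-similar of dimension $2$. The symmetries are described in Section~\ref{sec:koch}.
\item[(ii)] Let $\Gamma\subset\C$ be the limit set, not a circle, of a quasi-Fuchsian closed surface group. Take $A|_G$, or $\mathcal H^d|_\Gamma$ with $d=\dim\Gamma$. The group elements act as symmetries.
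\item[(iii)] Let $\Gamma$ be the Julia set, not a circle, of a monic polynomial of degree $b\ge2$ whose finite critical points all lie in the immediate basin of one finite attracting fixed point. An example is $z^2+c$ with $c\neq0$ inside the main cardioid. Take $A|_G$, or $\mathcal H^d|_\Gamma$ with $d=\dim\Gamma$. The inverse branches of the iterates are symmetries.
\item[(iv)] Let $\mu_1$ be Hausdorff measure on the Sierpi\'nski gasket ($d=\log3/\log2$) or carpet ($d=\log8/\log3$). Here $G$ is a triangle or a square. For $B$ take a small disk about the midpoint of a side, and use the similarities onto the cells along $\Gamma$. Their ratios are the negative powers of $b=2$, respectively $b=3$.
\item[(v)] Let $\mu_1$ be self-similar, let $w>0$ be continuous on $\overline G$, and let $\mathcal K\subset G$ be compact. Let $\mu_2$ be a finite measure on $\overline G$ with $\mu_2(B(z,r))=o(r^d)$ uniformly for $z\in\Gamma$. Then $w\mu_1|_{\overline G\setminus\mathcal K}+\mu_2$ is a perturbation of $\mu_1$ with boundary density $w$.
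\end{itemize}

In (ii) and (iii), the inequality $\dim\Gamma>1$ and the two conditions of Definition~\ref{def:ss} are standard facts about expanding conformal systems; see \cite{Bo,PU,Sul}. When $\mu_1$ is carried by $\Gamma$, it is singular with respect to $\omega$, because $\omega$ lives on a set of dimension one by Makarov's theorem \cite{Ma}. These measures are therefore outside the Szeg\H{o} class.

Section 2 contains the main theorem and the lemmas on which it rests. Section 3 gives its explicit form for the examples above. The proofs are collected in Section 4.

\section{Main results on self-similar measures}

Fix a quasiconformal extension of $\Phi$ to $\C$ and put
$$
\psi(\zeta):=\Phi^{-1}(e^{-i\zeta}).
$$
This function has period $2\pi$ and is analytic in the upper half-plane $\HH$. We use it to identify functions on $\Gamma$ with periodic functions on $\R$, so that $\omega$ becomes $dx/2\pi$.

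A symmetry $T$ defined near a point of $\Gamma$ \emph{induces} a map $s$ by the relation $\psi\circ s=T\circ\psi$ in $\HH$. By reflection, $s$ is real-analytic on an interval of $\R$, with $s'>0$. We call $\mu_1$ \emph{lattice} if there are an interval $I$, a positive real-analytic function $J$ on $I$ and a number $\ell>0$ such that
\begin{equation}\label{lattice}
\log\frac{J(s(x))\,s'(x)}{J(x)}\in\ell\mathbb Z
\end{equation}
for all induced maps $s$ between subintervals of $I$.

\begin{theorem}\label{main}
Let $\mu_1$ be self-similar of dimension $d$. There are a closed subgroup $\Lambda\ne\{0\}$ of $\R$, a function $\phi:\Gamma\to\R/\Lambda$ defined $\omega$-almost everywhere, and a function $a:\R/\Lambda\to(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] The Szeg\H{o} function $D(a(\phi+t),\cdot)$ exists for every $t\in\R/\Lambda$. It depends continuously on $t$, for uniform convergence on compact subsets of $\Omega$.
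\item[(ii)] If $\mu_0$ is a perturbation of $\mu_1$ with boundary density $w$, then, uniformly on compact subsets of $\Omega$,
\begin{equation}\label{general}
p_n(\mu_0,z)=\frac{n^{(d-1)/2}\,\Phi(z)^n\,\Phi'(z)^{d/2}}{D(w,z)\,D(a(\phi-\log n),z)}\,\{1+o(1)\}.
\end{equation}
\item[(iii)] If $\mu_1$ is not lattice, then $\Lambda=\R$. Thus, with a constant $\kappa=\kappa(\mu_1)>0$,
\begin{equation}\label{formula}
p_n(\mu_0,z)=\kappa\,n^{(d-1)/2}\,\frac{\Phi(z)^n\,\Phi'(z)^{d/2}}{D(w,z)}\,\{1+o(1)\}.
\end{equation}
\end{itemize}
\end{theorem}

In both the lattice and the non-lattice case, each compact subset of $\Omega$ is eventually free of zeros, and
$$
\frac{p_n(\mu_1,z)}{p_n(\mu_0,z)}\to D(w,z),\qquad \frac{p_n(\mu_0,z)}{p_{n+1}(\mu_0,z)}\to\frac1{\Phi(z)},\qquad z\in\Omega.
$$
For $w=1$ the first limit is the relative asymptotics of \cite[Theorem 2.1]{SS}. Here it holds in all of $\Omega$, without the PS condition and without an inequality between $\mu_0$ and $\mu_1$.

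The formulas \eqref{classical} were extended to smooth boundaries by Suetin \cite{Su} and Widom \cite{Wi}; see \cite{Bu,Hu} for recent refinements. Stylianopoulos \cite{St} proved the second one for domains with corners. The closest earlier work is that of Beckermann and Stylianopoulos \cite{BS}. For area measure on a quasidisk they estimate the error in Carleman's formula in terms of the Grunsky matrix. This gives strong asymptotics when the columns of that matrix tend to zero, which is not the case for the snowflake (see Section~\ref{sec:const}). For the equilibrium measure of a Julia set there are exact algebraic relations \cite{BGH}. For the Hausdorff measures of Section~\ref{sec:ex}, $n$-th root asymptotics follow from \cite{StTo}, and we know of no earlier strong asymptotics.

We now describe the ingredients of the proof. Write $p_n=p_n(\mu_0,\cdot)$ and
$$
q_n(z):=\int\frac{\overline{p_n(t)}}{z-t}\,d\mu_0(t),
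$$
and define in $\Omega$
\begin{equation}\label{fg}
f_n:=n^{(1-d)/2}\,p_n\,\Phi^{-n}(\Phi')^{-d/2},\qquad g_n:=n^{(d-1)/2}\,q_n\,\Phi^{n+1}(\Phi')^{d/2-1}.
\end{equation}
By orthogonality both functions are analytic at $\infty$, with $f_n(\infty)>0$ and $f_n(\infty)g_n(\infty)=1$. For given $n$ and $x\in\R$ put
$$
z_x:=\psi(x+i/n),\qquad \rho_x:=|\psi'(x+i/n)|/n,
$$
$$
A_n(x)^2:=\int_\R\bigl(|f_n|^2+|g_n|^2\bigr)(z_{x+h/n})\,\frac{dh}{1+h^2}.
$$
The first lemma does not use self-similarity.

\begin{lemma}\label{lem:bounds}
Let $\mu_0$ be a measure on $\overline G$ satisfying \eqref{reg}. Then $\int_0^{2\pi}A_n(x)^2dx\le C$. Moreover, there is an integer $M$ such that, for $n\ge Y\ge2$ and $|\Phi(t)|\le e^{Y/n}$,
\begin{equation}\label{growth}
n\rho_x^d\,|p_n(t)|^2\le C_Y\,A_n(x)^2\,(1+|t-z_x|/\rho_x)^{2M}.
\end{equation}
\end{lemma}

It follows that $\{f_n\}$ and $\{g_n\}$ are normal families whose limit functions lie in $H^2(\Omega)$. To identify these limits we magnify the measure about a random point of $\Gamma$.

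For $\zeta_0=x+iy$ with $0<y\le1$, let $\lambda:=y\psi'(\zeta_0)$ and
\begin{equation}\label{scenery}
\Psi(\zeta):=\frac{\psi(x+y\zeta)-\psi(\zeta_0)}{\lambda},\qquad \sigma(E):=|\lambda|^{-d}\mu_1(\psi(\zeta_0)+\lambda E).
\end{equation}
We call $\xi(\zeta_0):=(\Psi|_\HH,\sigma)$ the \emph{scenery} at $\zeta_0$. We use locally uniform convergence for maps and vague convergence for measures. By Koebe's distortion theorem and \eqref{reg}, the closure $X$ of the set of sceneries is a compact metrizable space.

Let $X_0$ be the set of limits of sceneries as $y\to0$. The corresponding limits of the maps $\Psi$ on all of $\C$ are quasiconformal homeomorphisms of $\C$, with dilatation at most that of $\Phi$. They are conformal in $\HH$, and $\Psi(i)=0$, $\Psi'(i)=1$. A limit measure $\sigma$ vanishes on $\Psi(\HH)$. For every $r>0$ it satisfies $\sigma(B(z,r))\le Cr^d$ for all $z$, and $\sigma(B(z,r))\ge cr^d$ for $z\in\Psi(\R)$.

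Real translations act continuously on $X$. The map $\tau_h$ replaces $\Psi$ and $\sigma$ by
$$
\frac{\Psi(\cdot+h)-\Psi(i+h)}{\Psi'(i+h)}\qquad\text{and}\qquad |\Psi'(i+h)|^{-d}\,\sigma\bigl(\Psi(i+h)+\Psi'(i+h)\,\cdot\,\bigr),
$$
so that $\tau_h\xi(x+iy)=\xi(x+hy+iy)$.

\begin{lemma}\label{lem:scenery}
There are a closed subgroup $\Lambda\neq\{0\}$ of $\R$, probability measures $\bP_t$ on $X_0$ indexed by $t\in\R/\Lambda$, and a continuous $2\pi$-periodic function $\phi$ from an open subset of $\R$ of full measure to $\R/\Lambda$, such that:
\begin{itemize}
\item[(i)] $\phi(s(x))=\phi(x)-\log s'(x)$ for every induced map $s$;
\item[(ii)] $\Lambda=\R$ unless $\mu_1$ is lattice;
\item[(iii)] if $y_j\to0$, $\log y_j\to t$ in $\R/\Lambda$, and $x$ is uniformly distributed modulo $2\pi$, then the law of $(x,\xi(x+iy_j))$ converges to $(2\pi)^{-1}dx\,\bP_{t+\phi(x)}(d\xi)$. For almost every $x$, the measure $\bP_{t+\phi(x)}$ is invariant and ergodic under the flow $\tau$.
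\end{itemize}
\end{lemma}

We call a scenery \emph{flat} if $\Psi(\zeta)=\zeta-i$ in $\HH$.

\begin{lemma}\label{lem:dich}
If $\Gamma$ contains no analytic arc, then there is no scenery in $X_0$ for which the inverse of $\Psi|_\HH$ is a polynomial. If $\Gamma$ contains an analytic arc, then for every $t$ and almost every $x$ the measure $\bP_{t+\phi(x)}$ is carried by flat sceneries.
\end{lemma}

The next definition describes the magnified pair $(p_n,q_n)$. Let $\nu$ be a complex Radon measure that vanishes near $0$ and for which $|\nu|(B(0,r))$ grows at most polynomially. For large $m$ put
$$
\mathcal C_m\nu(z):=\int\Bigl(\frac zt\Bigr)^m\frac{d\nu(t)}{z-t}.
$$
This is a locally integrable function on $\C$, and a change of $m$ adds a polynomial to it. We call any sum of $\mathcal C_m\nu$ and a polynomial a \emph{Cauchy transform} of $\nu$.

\begin{definition}\label{def:sol}
Let $\bP$ be a $\tau$-invariant probability measure on $X_0$. Consider a random quadruple $(\Psi,\sigma,u,v)$, where $\Psi$ is a quasiconformal map of $\C$ as above, $(\Psi|_\HH,\sigma)$ has law $\bP$, and $u,v$ are analytic for $\Im\zeta>1$. Assume that its law is invariant under $\tau_h$, which acts on $u$ and $v$ by $\zeta\mapsto\zeta+h$. Define $P$ and $Q$ by
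\begin{equation}\label{PQ}
P(\Psi(\zeta))=u(\zeta)e^{-i\zeta}\Psi'(\zeta)^{-d/2},\qquad
Q(\Psi(\zeta))=-iv(\zeta)e^{i\zeta}\Psi'(\zeta)^{d/2-1},
\end{equation}
where $\log\Psi'(i)=0$. The quadruple is a \textbf{stationary solution over $\bP$} if, almost surely where applicable:
\begin{itemize}
\item[(a)] $\E(|u(2i)|^2+|v(2i)|^2)<\infty$, and for $\Im\zeta>2$ the functions $u,v$ are the Poisson integrals of their values on $\Im\zeta=2$;
\item[(b)] $P$ extends to an entire function, and $|P(z)|\le A(1+|z|)^M$ on $\Psi(\{\Im\zeta\le4\})$ with $\E A^2<\infty$;
\item[(c)] $\displaystyle\liminf_{R\to\infty}\frac1R\,\E\int_{|z|<|\Psi(iR)|}|P|^2d\sigma<\infty$;
\item[(d)] $Q$ extends to a Cauchy transform of $\overline P\sigma$.
\end{itemize}
Its \textbf{means} are $U:=\E u(2i)$ and $V:=\E v(2i)$.
\end{definition}

\begin{lemma}\label{lem:limit}
Let $\mu_0$ be a perturbation of $\mu_1$ with boundary density $w$. Suppose that $-\log n\to t$ in $\R/\Lambda$, $f_n\to f$ and $g_n\to g$ along some sequence of degrees. Then for almost every $x$ there is a stationary solution over $\bP_{t+\phi(x)}$ with means
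$$
U=f^*(x),\qquad V=g^*(x)/w(x),
$$
where the star denotes boundary values.
\end{lemma}

The central step is the following reciprocity law. It shows that the ratio $V/\overline U$ is real and depends only on $\bP$.

\begin{proposition}\label{prop:rec}
Let $\bP$ be an ergodic $\tau$-invariant probability measure on $X_0$. Assume that $\Gamma$ contains no analytic arc, or that $\bP$ is carried by flat sceneries. Then the means of any two stationary solutions over $\bP$ satisfy
$$
U_1V_2=\overline{U_2V_1}.
$$
\end{proposition}

Several ideas in the proofs come from other subjects. Stationary solutions and Proposition~\ref{prop:rec} are modelled on the correctors of stochastic homogenization and on the div--curl lemma of Murat and Tartar; see \cite{JKO}. Sceneries come from fractal geometry \cite{BF}. Lemma~\ref{lem:scenery} is a form of the equidistribution of horocycles, with the lattice alternative familiar from renewal theory; compare \cite{La,Mc}. The proof of Lemma~\ref{lem:bounds} uses Dzyadyk's polynomial kernels \cite{DS} and an absorption argument of the type used for dominating sets in Bergman spaces \cite{Lu}.

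\section{Snowflakes, Julia sets and islands with lakes}

\begin{theorem}\label{thm:koch}
The measures in examples \textup{(i)} and \textup{(ii)} of Section~\ref{sec:ex} are not lattice. Hence \eqref{formula} holds for them and for their perturbations.
\end{theorem}

For the snowflake this gives
$$
\gamma_n(\mathcal H^d|_\Gamma)\sim\frac{\kappa\,n^{(d-1)/2}}{\capy(\Gamma)^{n+d/2}},\qquad d=\frac{\log4}{\log3}.
$$
It also gives $p_n(A|_{G\setminus\mathcal K},z)\sim\kappa\sqrt n\,\Phi(z)^n\Phi'(z)$, with another constant $\kappa$, which does not depend on the compact set of lakes $\mathcal K\subset G$. This constant differs from the one in \eqref{classical}.

\begin{proposition}\label{prop:const}
If $\Gamma$ contains no analytic arc and $A|_G$ is self-similar and not lattice, then $\kappa(A|_G)>1/\sqrt\pi$.
\end{proposition}

In the remaining examples the phase $\phi$ is explicit.

\begin{theorem}\label{thm:lattice}
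\textup{(i)} For the measures in example \textup{(iii)}, formula \eqref{formula} holds with $\kappa$ replaced by $\kappa(\log n)$, where $\kappa(\cdot)$ is positive, continuous and of period $\log b$.

\textup{(ii)} For the gasket and the carpet, formula \eqref{general} holds with $a(\phi-\log n)$ replaced by $\tilde a(\log(n|\Phi'|))$, where $\tilde a$ is a positive function of period $\log b$.
\end{theorem}

Our method gives neither a rate of convergence nor a closed form for $\kappa$. It does not decide whether the periodic functions in Theorem~\ref{thm:lattice} are non-constant.

\section{Proofs}

We repeatedly use quasisymmetry \cite[Chapter 3]{AIM}. A quasiconformal homeomorphism $F$ of $\C$ satisfies
\begin{equation}\label{qs}
\frac{|F(z_0)-F(z_1)|}{|F(z_0)-F(z_2)|}\le C\max(r^\alpha,r^{1/\alpha}),\qquad r=\frac{|z_0-z_1|}{|z_0-z_2|},
\end{equation}
where $C$ and $\alpha\in(0,1)$ depend only on the dilatation. This applies, with the same constants, to $\Phi$, to the limit maps $\Psi$, and to their inverses.

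\subsection{Proof of Lemma~\ref{lem:bounds}}
We begin with an inequality that will be used twice.

\begin{lemma}\label{lem:abs}
Let $E$ be a compact subset of a domain $E'$. Let $\mathcal M$ be a weak-star compact family of positive measures on $E$, each with infinite support. For every $\eps>0$ there is $C_\eps$ such that
$$
\max_E|F|^2\le\eps\sup_{E'}|F|^2+C_\eps\int|F|^2d\sigma
$$
for all $\sigma\in\mathcal M$ and all $F$ analytic in $E'$.
\end{lemma}

\begin{proof}
Otherwise there are $F_j$ and $\sigma_j$ with $\max_E|F_j|=1$, $\sup_{E'}|F_j|^2\le1/\eps$ and $\int|F_j|^2d\sigma_j\to0$. A subsequential limit of $F_j$ is not identically zero, yet it vanishes on an infinite subset of $E$.
\end{proof}

Koebe's theorem and \eqref{qs} give $\rho_x\asymp\dist(z_x,\Gamma)\asymp|z_x-\psi(x)|$. Put $k_x(t):=1+n|\Phi(t)-e^{-ix}|$. Then, for all $t\in\C$,
\begin{equation}\label{geo}
ck_x(t)^\alpha\le1+\frac{|t-z_x|}{\rho_x}\le Ck_x(t)^{1/\alpha},\qquad \int_0^{2\pi}\frac{n\,dx}{k_x(t)^2}\le C.
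\end{equation}
In particular, if $x'=x+h/n$ with $|h|\le\pi n$, then
\begin{equation}\label{geo2}
|z_x-z_{x'}|+\rho_x+\rho_{x'}\le C(1+|h|)^{1/\alpha}\min(\rho_x,\rho_{x'}).
\end{equation}
From \eqref{fg},
$$
|f_n(z_x)|^2\asymp n\rho_x^d|p_n(z_x)|^2,\qquad |g_n(z_x)|^2\asymp n\rho_x^{2-d}|q_n(z_x)|^2.
$$
Fix an integer $M$ with $\alpha M\ge2+d/\alpha$.

\emph{The bound for $g_n$.} Let $\mathcal J_n\ge0$ be a Jackson kernel of degree at most $n$ and integral one. We take its order so high that $\int_{-\pi}^\pi\mathcal J_n(\theta)(1+n|\theta|)^{2M/\alpha}d\theta\le C$. For $t\in\overline G$ set
$$
\Pi(t):=\int_{-\pi}^\pi\mathcal J_n(\theta)\Bigl(\frac{z_{x+\theta}-z_x}{z_{x+\theta}-t}\Bigr)^Md\theta.
$$
Expand $\bigl((\Phi^{-1}(\eta)-z_x)/(\Phi^{-1}(\eta)-t)\bigr)^M$ in powers of $1/\eta$. The constant term is $1$. For $k\ge1$ the coefficient of $\eta^{-k}$ is a polynomial in $t$ of degree at most $k$ that vanishes at $z_x$. Hence $\Pi$ is a polynomial of degree at most $n$, and $\Pi(z_x)=1$.

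Since $|z_{x+\theta}-t|\ge c\rho_{x+\theta}$, inequality \eqref{geo2} bounds the fraction under the integral by $C(1+n|\theta|)^{2/\alpha}\rho_x/|z_x-t|$. Therefore $|\Pi(t)|\le C(\rho_x/|z_x-t|)^M$ on $\overline G$, and \eqref{reg} gives $\int|\Pi|\,d\mu_0\le C\rho_x^d$. By orthogonality,
$$
q_n(z_x)=\int\frac{\Pi(t)\overline{p_n(t)}}{z_x-t}\,d\mu_0(t).
$$
The Cauchy--Schwarz inequality and \eqref{geo} now yield
\begin{equation}\label{gbound}
|g_n(z_x)|^2\le CB_n(x),\qquad B_n(x):=\int\frac{n|p_n(t)|^2}{k_x(t)^2}\,d\mu_0(t),\qquad \int_0^{2\pi}B_n\,dx\le C.
\end{equation}

\emph{The bound \eqref{growth}.} Let $G_Y:=\{|\Phi|\le e^{Y/n}\}$ and $z^*:=\psi(x+2iY/n)$. In this paragraph constants may depend on $Y$. On $G_Y$ we have $|t-z^*|\asymp\rho_x+|t-z_x|$. By the maximum principle for $p_n(t)/(t-z^*)^M$, it is enough to prove \eqref{growth} for $t=\psi(x'+iY/n)$, where $x'=x+h/n$ and $|h|\le\pi n$.

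The function $|f_n\circ\psi|^2$ is bounded and subharmonic for $\Im\zeta\ge1/n$. It is therefore dominated by its Poisson integral, which gives
$$
n\rho_{x'}^d|p_n(t)|^2\le C|f_n(t)|^2\le C(1+h^2)A_n(x)^2.
$$
Now \eqref{growth} follows from \eqref{geo}, \eqref{geo2} and the choice of $M$.

\emph{The bound for $f_n$.} We may assume that $n$ is large. Let $r_x:=|z_x-\psi(x)|$. By \eqref{geo}, $B(\psi(x),2r_x)\subset G_Y$ for a fixed $Y$. Rescale this disk to $E'=B(0,2)$ and apply Lemma~\ref{lem:abs} with $E=\overline{B(0,1)}$. By \eqref{reg}, the rescaled measures $r_x^{-d}\mu_0$ and their limits give mass comparable to $r^d$ to $B(0,r)$ for $r\le1$, so their supports are infinite. Using \eqref{growth} we obtain
$$
|f_n(z_x)|^2\le C\eps A_n(x)^2+C_\eps B_n(x).
$$
Add \eqref{gbound} and integrate. Since
$\int_0^{2\pi}A_n^2\,dx=\pi\int_0^{2\pi}(|f_n|^2+|g_n|^2)(z_x)\,dx<\infty$,
the term containing $\eps$ can be absorbed when $\eps$ is small. \qed

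\subsection{Proof of Lemma~\ref{lem:scenery}}\label{sec:scen}
Choose $x_*\in\R$ with $\psi(x_*)=z_*$. Let $\Delta$ be a small disk about $x_*$ on which $\psi$ is injective and such that $\overline{\psi(\Delta)}\subset B$. Let $I\subset\Delta$ be a compact interval centered at $x_*$. Denote by $\mathcal S$ the family of maps induced by the symmetries in Definition~\ref{def:ss}(b). These maps are univalent in $\Delta$. By Koebe's theorem, the functions $s'/|s(I)|$ and their reciprocals are locally uniformly bounded there. We need two facts.

\emph{Covering.} Let $I'$ be an interval with $|I'|\le1$. By \eqref{qs}, the arc $\psi(I')$ contains a set $\Gamma\cap B(z,r)$ with $z\in\Gamma$ and $r\asymp\diam\psi(I')$. Definition~\ref{def:ss}(b) and \eqref{qs} then give $s\in\mathcal S$ with
\begin{equation}\label{copy}
s(I)\subset I',\qquad |s(I)|\ge c|I'|.
\end{equation}
Repeat this in the remaining intervals a bounded number of times, and discard the very short pieces. We find that for every $\eps>0$ there is $\delta>0$ with the following property. Every such $I'$ is covered, up to measure $\eps|I'|$, by non-overlapping intervals $s(I)\subset I'$ of length at least $\delta|I'|$. In particular, the intervals $s(I)$, $s\in\mathcal S$, cover almost all of $\R$.

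\emph{Invariance.} We have
\begin{equation}\label{inv}
\dist\bigl(\xi(s(x)+iys'(x)),\,\xi(x+iy)\bigr)\to0,\qquad y\to0,
\end{equation}
uniformly for $s\in\mathcal S$ and $x\in I$. Indeed, $\psi\circ s=T\circ\psi$, and after the rescalings in \eqref{scenery} both $s$ and $T$ tend to the identity, uniformly by Koebe's theorem. For the same reason \eqref{inv} holds locally uniformly for any single induced map.

For $H\in C(X)$ write $H(\zeta):=H(\xi(\zeta))$. This function is uniformly continuous in the hyperbolic metric, because $X$ is compact and a change of base point acts continuously on sceneries. By a diagonal argument, every sequence $y_k\to0$ has a subsequence along which
\begin{equation}\label{young}
H(x+iy_ke^t)\to\bR_{x,t}(H)\quad\text{weak-star in }L^\infty(dx),
\end{equation}
for all $t\in\R$ and $H\in C(X)$. Here the $\bR_{x,t}$ are probability measures on $X_0$, and $\bR_{x,t}(H)$ is uniformly continuous in $t$, uniformly in $x$. We call $\bR$ a \emph{limit family}.

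Approximation by step functions shows that $t$ in \eqref{young} may be replaced by a continuous function $t(x)$. The convergence is uniform when this function and the test function range over compact subsets of $C(I)$. Hence \eqref{inv} gives, for every induced map $s$ and almost every $x$ in its domain,
\begin{equation}\label{inv2}
\bR_{s(x),\,t+\log s'(x)}=\bR_{x,t},\qquad t\in\R.
\end{equation}
The set of limit families is closed under translations in $t$ and under weak-star limits.

Fix a limit family $\bR$. Choose $x_0$ that is a Lebesgue point of $x\mapsto\bR_{x,t}(H)$ for countable dense sets of $t$ and $H$, and put $\bP_t:=\bR_{x_0,t}$. Let $s_k$ satisfy \eqref{copy} for $I'=[x_0,x_0+1/k]$. Along a subsequence, $ks_k'\to J$ uniformly on $I$, where $J$ is positive and analytic. By \eqref{inv2},
$$
\bR_{x,\,t+\log k}(H)=\bR_{s_k(x),\,t+\log(ks_k'(x))}(H)\to\bP_{t+\log J(x)}(H)
$$
in measure on $I$. So there is a limit family, along some sequence $y_k\to0$, that equals $\bP_{t+\log J(x)}$ for $x\in I$.

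Let $\Lambda$ be the group of periods of the continuous map $t\mapsto\bP_t$. Applying \eqref{inv2} to the new family, we get
\begin{equation}\label{period}
\log\bigl(J(s(x))\,s'(x)/J(x)\bigr)\in\Lambda
\end{equation}
for every induced map $s$ between subintervals of $I$. Taking $s(I)\subset I$ very short shows that $\Lambda\neq\{0\}$. If $\Lambda\ne\R$, then \eqref{period} is \eqref{lattice}. This proves (ii).

Define $\phi(s(x)):=\log J(x)-\log s'(x)$ modulo $\Lambda$, for all induced maps $s$ on open subintervals of $I$. By \eqref{period} this definition is consistent. The domain of $\phi$ is open and has full measure, and (i) holds.

Since $\R/\Lambda$ is compact, we may pass to a subsequence along which $\log y_k$ converges modulo $\Lambda$. After a shift of the index of $\bP_t$, we then have
\begin{equation}\label{young2}
H(x+iy_ke^t)-\bP_{\log y_k+t+\log J(x)}(H)\to0\quad\text{weak-star on }I.
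\end{equation}
Fix $H$ with $|H|\le1$ and $\eps>0$. Let $y\le y_k$, let $I'$ have length $y/y_k$, and cover $I'$ as above. On each piece $s(I)$ use the substitution $x'=s(x)$. Then $y/s'(x)=y_ke^{t(x)}$, where $e^{-t(x)}=s'(x)/|I'|$ ranges over a compact family of positive functions that depends only on $\eps$. By \eqref{inv}, \eqref{young2} and the definition of $\phi$, we can fix $k$ so large that
\begin{equation}\label{window}
\Bigl|\frac1{|I'|}\int_{I'}\bigl\{H(x'+iy)-\bP_{\log y+\phi(x')}(H)\bigr\}\,dx'\Bigr|\le3\eps
\end{equation}
for all $y\le y_k$ and all intervals $I'$ of length $Ly$, where $L:=1/y_k$.

The convergence in (iii) follows from \eqref{window}. The limit is $\tau$-invariant because $\tau_h\xi(x+iy)=\xi(x+hy+iy)$. Finally, put $H_L:=L^{-1}\int_0^LH\circ\tau_h\,dh\in C(X)$. By \eqref{window} and the continuity of $\phi$, we have $|H_L(\xi)-\bP_{t+\phi(x)}(H)|\le3\eps$ almost surely for the limit law. Now $H_L$ and $H$ have the same conditional expectation on the invariant sets. Letting $\eps\to0$, with $H$ in a countable dense set, we conclude that $\bP_{t+\phi(x)}$ is ergodic for almost every $x$. \qed

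\subsection{Proof of Lemma~\ref{lem:dich}}
Suppose that $(\Psi|_\HH)^{-1}$ is a polynomial $\Theta$ for some scenery in $X_0$. Then $\Theta$ is real on $\Psi(\R)$. Choose a disk $B'$ centered on $\Psi(\R)$ in which $\Theta$ is univalent. The curve $\Psi(\R)$ is a limit of magnified copies of $\Gamma$. By Definition~\ref{def:ss}(b), there are univalent maps of $B$ into a fixed compact subset of $B'$ that carry $\Gamma\cap B$ into these copies and whose derivatives at $z_*$ are bounded away from zero. A subsequential limit $T$ is univalent, and $\Theta\circ T$ is real on $\Gamma\cap B$. So $\Gamma$ contains an analytic arc.

Now suppose that $\Gamma$ contains an analytic arc. By Definition~\ref{def:ss}(b), the arc $\psi(I)$ is analytic, and so are all the arcs $\psi(s(I))$. Hence $\psi|_\HH$ continues conformally across almost every $x\in\R$. At such an $x$, the maps $\Psi$ in \eqref{scenery} tend to $\zeta-i$ in $\HH$. The claim follows from Lemma~\ref{lem:scenery}(iii). \qed

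\subsection{Proof of Lemma~\ref{lem:limit}}
Let $x$ be uniformly distributed modulo $2\pi$. Let $\Psi_n,\sigma_n,\lambda$ be given by \eqref{scenery} with $\zeta_0=x+i/n$, so that $|\lambda|=\rho_x$. Define $\sigma_n^0$ in the same way, with $\mu_0/w(x)$ in place of $\mu_1$. By Definition~\ref{def:pert}, $\sigma_n^0-\sigma_n\to0$ vaguely for almost every $x$. Put
$$
u_n(\zeta):=f_n(\psi(x+\zeta/n)),\qquad v_n(\zeta):=g_n(\psi(x+\zeta/n))/w(x).
$$
At the point $\psi(x+\zeta/n)$ we have $\Phi=e^{-ix}e^{-i\zeta/n}$ and $\Phi'=-i\Phi/(n\lambda\Psi_n'(\zeta))$. Hence there is a number $c_n=c_n(x)$, with $|c_n|^2=1/(n\rho_x^d)$, such that the functions
$$
P_n(z):=p_n(z_x+\lambda z)/c_n,\qquad Q_n(z):=n\lambda c_n\,q_n(z_x+\lambda z)/w(x)
$$
satisfy \eqref{PQ} with $e^{\pm i\zeta}$ replaced by $e^{\pm i\zeta(1+d/(2n))}$. A change of variables gives
\begin{equation}\label{Qn}
Q_n(z)=\int\frac{\overline{P_n(t)}}{z-t}\,d\sigma_n^0(t).
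\end{equation}

By subharmonicity, $u_n$ and $v_n$ are bounded by a multiple of $A_n(x)$ on each compact subset of $\{\Im\zeta>1\}$, and
\begin{equation}\label{ui}
\int_\R\bigl(|u_n|^2+|v_n|^2\bigr)(h+2i)\,\frac{dh}{1+h^2}\le CA_n(x)^2.
\end{equation}
By Lemma~\ref{lem:bounds}, the laws of $(x,\Psi_n,\sigma_n,\sigma^0_n,u_n,v_n,A_n)$ are therefore tight. Pass to a weakly convergent subsequence. By Skorokhod's representation theorem we may assume almost sure convergence to a limit $(x,\Psi,\sigma,\sigma,u,v,A)$, with $\E A^2<\infty$.

Replacing $x$ by $x+h/n$ applies $\tau_h$ to $(\Psi_n,\sigma_n,u_n,v_n)$, up to a factor $w(x)/w(x+h/n)$ in $v_n$. This factor tends to $1$ in measure. So the law of $(x,\Psi,\sigma,u,v)$ is invariant under $\tau_h$, with $x$ left fixed. We now check conditions (a)--(d) of Definition~\ref{def:sol}.

The moment bound in (a) follows from Fatou's lemma. The Poisson representation holds for $u_n$ and $v_n$, and \eqref{ui} allows us to pass to the limit in it.

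By \eqref{geo} and \eqref{growth}, the $P_n$ are locally bounded in $\C$. They converge near $\Psi(2i)$, and hence everywhere by Vitali's theorem. Inequality \eqref{growth} with $Y=5$ gives (b).

For $n\ge R\ge2$, the condition $|z|<|\Psi_n(iR)|$ implies $k_x(z_x+\lambda z)\le CR$, by \eqref{qs}. Therefore
$$
\E\int_{|z|<|\Psi_n(iR)|}|P_n|^2d\sigma_n^0\le C\int_0^{2\pi}\!\!\int_{\{k_x\le CR\}}n|p_n|^2\,d\mu_0\,dx\le CR,
$$
and Fatou's lemma gives (c).

For $m>M+d$, identity \eqref{Qn} shows that $Q_n-\mathcal C_m(\overline{P_n}\sigma_n^0)$ is a polynomial of degree less than $m$. Both terms converge locally uniformly in $\Psi(\{\Im\zeta>1\})$, the tails of the integrals being controlled by \eqref{reg} and \eqref{growth}. This gives (d).

Finally, condition on $x$. For almost every $x$ the conditional law is $\tau$-invariant and satisfies (a)--(d); for (c) we use Fatou's lemma again. By Lemma~\ref{lem:scenery}(iii) it is a stationary solution over $\bP_{t+\phi(x)}$. As functions of $x$, the values $u_n(2i)$ and $v_n(2i)$ are bounded in $L^2$ and converge weakly to $f^*$ and $g^*/w$. Testing against continuous functions of $x$, we find $\E[u(2i)\mid x]=f^*(x)$ and $\E[v(2i)\mid x]=g^*(x)/w(x)$. \qed

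\subsection{Proof of Proposition~\ref{prop:rec}}
Realize the two solutions with a common scenery $\xi$, conditionally independent given $\xi$. Their joint law is $\tau$-invariant. Let $\Psi$ be the quasiconformal extension that belongs to the first solution. Conditions (a)--(d) do not depend on the choice of extension. In pathwise estimates below, constants may be random.

\emph{Step 1: ergodic averages.} By (a) and Birkhoff's theorem, $u_j$ and $v_j$ almost surely have mean values $\langle u_j\rangle$ and $\langle v_j\rangle$ on the line $\Im\zeta=2$, the same in both directions. Integration by parts in the Poisson formula gives
\begin{equation}\label{means}
u_j(R\zeta)\to\langle u_j\rangle,\qquad v_j(R\zeta)\to\langle v_j\rangle,\qquad R\to\infty,
\end{equation}
locally uniformly in $\HH$.

Define measures on the closed lower half-plane by
$$
e_{jk}(E):=\int_{\Psi(E)}P_j\overline{P_k}\,d\sigma.
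$$
By \eqref{PQ}, $\tau_h$ replaces $P_j\circ\Psi$ by $e^{ih}\Psi'(i+h)^{d/2}(P_j\circ\Psi)(\cdot+h)$. So $\tau_h$ simply translates $e_{jk}$. By \eqref{qs}, for a small fixed $c>0$ and large $R$, the map $\Psi$ takes the square $[0,cR]\times[-cR,0]$ into the disk that appears in (c). Stationarity, (c) and the Cauchy--Schwarz inequality now give
\begin{equation}\label{intensity}
\E\,|e_{jk}|\bigl([0,1)\times(-\infty,0]\bigr)<\infty.
\end{equation}
Apply Birkhoff's theorem to the masses of the vertical strips of width one, and also to the variation of their parts below depth $N$. The mean density of the latter decreases to zero as $N\to\infty$. Hence, almost surely, the measures $e^R_{jk}(E):=R^{-1}e_{jk}(RE)$ satisfy
\begin{equation}\label{blow}
e_{jk}^R\to m_{jk}\,dx|_\R\ \text{ vaguely},\qquad |e^R_{jk}|(B(0,r))\le Cr\quad(r,R\ge1).
\end{equation}
Here the $m_{jk}$ are random numbers, and $m_{21}=\overline{m_{12}}$. We shall prove that almost surely
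\begin{equation}\label{divcurl}
\langle u_1\rangle\langle v_2\rangle=2\pi m_{12}.
\end{equation}

This implies the proposition. Indeed, the same proof gives $\langle u_2\rangle\langle v_1\rangle=2\pi m_{21}$. The conditional expectations of $\langle u_j\rangle$ and $\langle v_j\rangle$ given $\xi$ are invariant functions of $\xi$, so by ergodicity they equal $U_j$ and $V_j$. Conditional independence then yields $U_1V_2=2\pi\E m_{12}=\overline{U_2V_1}$.

\emph{Step 2: the product $W:=P_1Q_2$ is a Cauchy transform of $P_1\overline{P_2}\sigma$.} Take $m>2M+d$, and write $Q_2=\mathcal C_m(\overline{P_2}\sigma)+T_0$ with a polynomial $T_0$. Then
\begin{equation}\label{liouville}
W(z)-\mathcal C_m(P_1\overline{P_2}\sigma)(z)
=P_1(z)T_0(z)+\int\Bigl(\frac zt\Bigr)^m\frac{P_1(z)-P_1(t)}{z-t}\,\overline{P_2(t)}\,d\sigma(t),
\end{equation}
and the right side is entire. Let $z=\Psi(\zeta)$. By \eqref{qs}, each of $1+|z|$ and $1+|\zeta|$ is bounded by a multiple of a power of the other, and $\Psi(B(\zeta,1))$ contains a disk about $z$ of radius $c(1+|z|)^{-C}$.

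If $\Im\zeta\le3$, then (b) and Cauchy's estimate bound the divided difference in \eqref{liouville} by $C(1+|z|)^C(1+|t|)^M$. So the right side has polynomial growth there. If $\Im\zeta\ge3$, we use the left side. The exponentials in \eqref{PQ} cancel:
\begin{equation}\label{W}
W(\Psi(\zeta))\,\Psi'(\zeta)=-iu_1(\zeta)v_2(\zeta).
\end{equation}
By (a) and Koebe's theorem, $W$ has polynomial growth there. So does $\mathcal C_m(P_1\overline{P_2}\sigma)$, since the disk just mentioned misses the support of $\sigma$. By Liouville's theorem, \eqref{liouville} is a polynomial.

\emph{Step 3: passage to large scales.} Increase $m$ so that $m>d+2/\alpha$ and so that the polynomial parts of $W$ and $Q_2$ have degree less than $m$. Put
$$
L_R(z):=\Psi(iR)+R\Psi'(iR)z,\qquad \Psi_R(\zeta):=L_R^{-1}(\Psi(R\zeta)),\qquad W_R:=\Psi'(iR)\,W\circ L_R.
$$
By Step 2, $W_R=\mathcal C_m\nu_R+T_R$, where $\nu_R$ is the image of $e_{12}^R$ under $\Psi_R$ and $T_R$ is a polynomial of degree less than $m$.

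Every sequence $R\to\infty$ has a subsequence along which $\Psi_R$ converges to a quasiconformal map $\Psi_\infty$. The restriction of $\Psi_\infty$ to $\HH$ belongs to a scenery in $X_0$, because $X_0$ is compact and invariant under changes of base point. Let $\Theta$ be the inverse of that restriction, defined on $\Omega_\infty:=\Psi_\infty(\HH)$. By \eqref{qs} and \eqref{blow}, $\mathcal C_m\nu_R$ converges in the sense of distributions to
$$
m_{12}\int_\R\frac{z^m\,dh}{\Psi_\infty(h)^m\,(z-\Psi_\infty(h))}.
$$
We evaluate the integral by residues in $\HH$. The pole at $h=i$ contributes a polynomial in $z$. If $z\in\Omega_\infty$, the pole at $h=\Theta(z)$ contributes $-2\pi i\Theta'(z)$.

On the other hand, \eqref{means} and \eqref{W} show that $W_R\to-i\langle u_1\rangle\langle v_2\rangle\Theta'$ in $\Omega_\infty$. So the polynomials $T_R$ converge. We conclude that there is a polynomial $T_\infty$ with
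\begin{equation}\label{key}
T_\infty=-i\bigl(\langle u_1\rangle\langle v_2\rangle-2\pi m_{12}\bigr)\Theta'\ \text{ in }\Omega_\infty,
\qquad W_R\to T_\infty\ \text{ in }\C\setminus\overline{\Omega_\infty},
\end{equation}
the convergence being that of distributions.

If $\Gamma$ contains no analytic arc, then $\Theta'$ is not a polynomial, by Lemma~\ref{lem:dich}. The first relation in \eqref{key} then proves \eqref{divcurl}.

\emph{Step 4: flat sceneries.} Now $\Psi(\zeta)=\zeta-i$ in $\HH$ and $\Theta'=1$. We use $d>1$ to show that $T_\infty=0$. Let $\mathcal L:=\{\Im z=-1\}$. Covering by disks of radius comparable to $\delta y$ gives
\begin{equation}\label{thin}
\sigma\{z\in B(-i,y):\dist(z,\mathcal L)\le\delta y\}\le C\delta^{d-1}y^d,\qquad 0<\delta<1,
\end{equation}
with a non-random $C$. Consider the rectangles
\begin{align*}
E_y&:=\{\zeta-i:\ |\Re\zeta|\le y,\ \delta y\le-\Im\zeta\le y\},\\
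E_y'&:=\{\zeta-i:\ |\Re\zeta|<2y,\ \delta y/2<-\Im\zeta<2y\}.
\end{align*}
By \eqref{thin} we can fix $\delta\le1/4$ so that $\sigma(E_y)\ge cy^d$ for all $y$. Rescale $y^{-d}\sigma|_{E_y}$ to $E_1$. These measures and their limits are non-zero and have no atoms, so Lemma~\ref{lem:abs} applies to them with non-random constants.

Put
$$
\beta_k:=2^{k(d-1)}\,\E\max_{E_{2^k}}|P_1|^2,\qquad k\ge0.
$$
By (b), $\beta_k\le C\theta^k$ with $\theta:=2^{2M+d}$. The rectangle $E_y'$ is covered by $E_{2y}$ and four horizontal translates of $E_{y/2}$, and $|P_1|$ is stationary under horizontal translations. Also, \eqref{qs} and \eqref{intensity} give $\E\int_{E_y}|P_1|^2d\sigma\le Cy$ for $y\ge1$. Lemma~\ref{lem:abs}, with $\eps$ small enough, therefore yields
$$
\beta_k\le\frac{\beta_{k-1}+\beta_{k+1}}{4\theta}+C,\qquad k\ge1.
$$
For each $k$, the finite number $\beta:=\sup_j\theta^{-|j-k|}\beta_j$ then satisfies $\beta\le\max(\beta_0,\beta/2+C)$. So the $\beta_k$ are bounded.

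Set
$$
P_{j,R}:=R^{(d-1)/2}P_j\circ L_R,\qquad Q_{2,R}:=R^{(1-d)/2}Q_2\circ L_R,\qquad \sigma_R(E):=R^{-d}\sigma(L_R(E)).
$$
Then $W_R=P_{1,R}Q_{2,R}$ and $L_R(E_1)=E_R$. By Fatou's lemma, almost surely $P_{1,R}$ is bounded on $E_1$ along some sequence $R=2^k\to\infty$. We use that sequence in Step 3.

The measure $|P_{2,R}|^2\sigma_R$ is the image of $e_{22}^R$ under $\Psi_R$. By \eqref{blow} it is locally bounded and tends to zero on compact sets that miss $\mathcal L$. By \eqref{thin}, thin neighborhoods of $\mathcal L$ have locally small $\sigma_R$-measure, uniformly in $R$. The Cauchy--Schwarz inequality therefore shows that $|P_{2,R}|\sigma_R$ tends to zero on every compact set. It also bounds the mass of $B(0,r)$ by $Cr^{(d+1/\alpha)/2}$ for $r\ge1$. Hence $\mathcal C_m(\overline{P_{2,R}}\sigma_R)\to0$ in $L^1_{\rm loc}(\C)$.

The function $Q_{2,R}$ differs from this transform by a polynomial of degree less than $m$. It tends to zero above $\mathcal L$, because of the factor $e^{i\zeta}$ in \eqref{PQ}. So the polynomials tend to zero, and $Q_{2,R}\to0$ in $L^1_{\rm loc}(\C)$. Thus $W_R\to0$ in $L^1(E_1)$. By \eqref{key}, $T_\infty=0$, and \eqref{divcurl} follows. \qed

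\subsection{Proof of Theorem~\ref{main}}
Take $\Lambda$, $\phi$ and $\bP_t$ from Lemma~\ref{lem:scenery}. Suppose that $\bP_t$ satisfies the hypotheses of Proposition~\ref{prop:rec} and carries a stationary solution with $UV>0$. In that case put $a(t):=V/\overline U>0$. By the proposition, this number does not depend on the solution. For all other $t$ put $a(t):=1$.

Let $n\to\infty$ through any sequence along which $-\log n\to t$ in $\R/\Lambda$. By Lemma~\ref{lem:bounds} we may pass to a subsequence with $f_n\to f$ and $g_n\to g$. Here $f,g\in H^2(\Omega)$, $f(\infty)>0$ and $f(\infty)g(\infty)=1$. By Lemmas~\ref{lem:scenery} and \ref{lem:dich}, Proposition~\ref{prop:rec} applies to $\bP_{t+\phi(x)}$ for almost every $x$.

Apply the proposition to two copies of the solution given by Lemma~\ref{lem:limit}. It shows that $f^*g^*$ is real almost everywhere. An $H^1$ function with real boundary values is constant, so $fg\equiv1$. Thus both $f$ and $1/f$ lie in $H^2(\Omega)$, and $f$ is outer. Moreover $UV=1/w(x)>0$, and the definition of $a$ gives
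$$
|f^*(x)|^{-2}=w(x)\,a(\phi(x)+t)\qquad\text{for almost every }x.
$$
Consequently $\log a(\phi+t)\in L^1(\omega)$ and
$$
f=F_t/D(w,\cdot),\qquad F_t:=1/D(a(\phi+t),\cdot).
$$
This limit does not depend on the subsequence. Hence $f_n\to F_t/D(w,\cdot)$ along every sequence with $-\log n\to t$. Such sequences exist for every $t$, because $\log(n+1)-\log n\to0$ and $\R/\Lambda$ is a circle or a point.

To prove continuity, take $\mu_0=\mu_1$ and let $t_k\to t$. Choose $n_k\ge k$ so that $-\log n_k$ is within $1/k$ of $t_k$ and $f_{n_k}$ is within $1/k$ of $F_{t_k}$, in a metric for locally uniform convergence. Then $f_{n_k}\to F_t$, and so $F_{t_k}\to F_t$. This is (i). Part (ii) now follows from the compactness of $\R/\Lambda$. Part (iii) follows from Lemma~\ref{lem:scenery}(ii), with $\kappa=a^{-1/2}$. \qed

\subsection{Proof of Theorem~\ref{thm:koch}}\label{sec:koch}
Place the snowflake so that one of its three sides is the Koch arc $\gamma$ above $[0,1]$ and the other two lie in $\{\Im z\le0\}$. Each piece of generation $k$ lies in a rhombus with angles $\pi/3$ and $2\pi/3$ whose long diagonal is the chord of that piece. These chords are distinct edges of a triangular lattice, so the rhombi have disjoint interiors. It follows that the direct similarity of $\gamma$ onto any piece, preserving the direction of $\Gamma$, is a symmetry of both measures on the open rhombus of $\gamma$. This verifies Definition~\ref{def:ss}(b) with $B=B(1/4,1/8)$. Condition (a) is standard.

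Suppose that one of the two measures is lattice. By \eqref{copy} we can transport \eqref{lattice} to an interval about $x_*$, where $\psi(x_*)=1/4$. Let $F$ be a primitive of $J$, continued analytically near $x_*$. Put $\Theta:=F\circ\psi^{-1}$ and $N:=\Theta''/\Theta'$. These functions are analytic on a subdomain of $\Omega$ that contains $\Omega\cap B(1/4,r)$ for some $r>0$, and $\Theta$ is real on $\Gamma$ near $1/4$.

In base three, $1/4=0.020202\ldots$. Hence, for odd $k$, the translation by $h_k:=2\cdot3^{-k}$ is a symmetry near $1/4$. For large $k$, the left side of \eqref{lattice} is constant for the induced map, since it is continuous and takes discrete values. So $\Theta(z+h_k)$ is an affine function of $\Theta(z)$, and $N(z+h_k)=N(z)$ for all $z\in\Omega$ close enough to $1/4$.

The two middle pieces of $\gamma$ lie in the strip $1/3\le\Re z\le2/3$. By iteration, the open vertical ray above a point of the ternary Cantor set lies in $\Omega$ whenever that point is not a triadic rational. This applies to $1/4$ and to $1/4+h_k$. Analytic continuation along these rays gives
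$$
N(1/4+h_k+iy)=N(1/4+iy),\qquad 0<y<r/2,
$$
for all large odd $k$. Letting $k\to\infty$, we see that $N$ is constant. So $\Theta$ extends to an entire function with non-vanishing derivative, and $\Gamma$ is analytic near $1/4$. This is false.

In the quasi-Fuchsian case, the group elements induce a cocompact Fuchsian group in the variable $\eta=e^{-ix}$. Suppose that \eqref{lattice} holds, and regard the primitive $F$ of $J$ as a function of $\eta$. Take a hyperbolic element whose attracting fixed point lies inside the arc that corresponds to $I$. Near that point, $F$ conjugates it to an affine map. By the uniqueness of the linearizing coordinate, $F$ is a M\"obius map with its pole at the repelling fixed point. This is impossible, because the pairs of fixed points of hyperbolic elements are dense among all pairs of points of the circle. \qed

\subsection{Proof of Proposition~\ref{prop:const}}\label{sec:const}
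Let $\varphi:=\Phi^{-1}$, and write the Faber polynomials as
$F_k(\varphi(\eta))=\eta^k+k\sum_{l\ge1}b_{kl}\eta^{-l}$.
The area theorem gives, as in \cite{BS},
$$
\int_G|F_k'|^2dA=\pi k(1-\eps_k),\qquad \eps_k:=\sum_{l\ge1}kl|b_{kl}|^2.
$$
The extremal property of $p_n$ yields $f_n(\infty)^{-2}\le\pi(1-\eps_{n+1})$. Thus $\kappa\ge1/\sqrt\pi$, and equality forces $\eps_k\to0$.

Suppose that $\eps_k\to0$. The Grunsky kernel
$$
K(\eta_1,\eta_2):=\frac{\varphi'(\eta_1)\varphi'(\eta_2)}{(\varphi(\eta_1)-\varphi(\eta_2))^2}-\frac1{(\eta_1-\eta_2)^2}
=-\sum_{k,l\ge1}kl\,b_{kl}\,\eta_1^{-k-1}\eta_2^{-l-1}
$$
then satisfies, with $Z_n:=\{1+1/n<|\eta|<1+3/n\}$,
$$
\int_{Z_n}\int_{Z_n}|K|^2\,dA\,dA\le\frac Cn\sum_{k\ge1}k\eps_k(1+1/n)^{-2k}=o(n).
$$
The annulus $Z_n$ contains $n$ disjoint disks of radius $1/n$. For one of them, $O_n$, the integral over $O_n\times O_n$ tends to zero. This integral is invariant under affine changes of the variable and of $\varphi$. Magnifying about $O_n$, we obtain a scenery in $X_0$ whose map $\Psi|_\HH$ has zero Grunsky kernel. That map is M\"obius and fixes $\infty$, so it is affine. This contradicts Lemma~\ref{lem:dich}. \qed

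\subsection{Proof of Theorem~\ref{thm:lattice}}
Let $I$ and $\mathcal S$ be as in Section~\ref{sec:scen}, formed with the symmetries listed in Section~\ref{sec:ex}. For a Julia set, $\Phi$ conjugates the polynomial to $\eta\mapsto\eta^b$. So the maps $s\in\mathcal S$ have $s'=b^{-k}$, and we put $\tilde\phi:=\phi$. For the gasket and the carpet, $|\psi'(s(x))|\,s'(x)=b^{-k}|\psi'(x)|$, and we put $\tilde\phi:=\phi-\log|\psi'|$. In both cases Lemma~\ref{lem:scenery}(i) gives
$$
\tilde\phi(s(x))=\tilde\phi(x)+k\log b.
$$
Letting $s(I)$ shrink to an interior point of $I$, we see by continuity that $\tilde\phi$ is constant inside $I$. For every large $k$ there is such an induced map with $s(I)$ inside $I$. Hence $k\log b\in\Lambda$ for all large $k$, and so $\log b\in\Lambda$. Since the intervals $s(I)$ cover almost all of $\R$, the function $\tilde\phi$ is constant almost everywhere.

In the first case, $D(a(\phi+t),z)$ is therefore independent of $z$, and (i) follows from Theorem~\ref{main}. In the second case, $\phi=\mathrm{const}-\log|\Phi'|$ on $\Gamma$, which gives (ii). \qed

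\end{document}
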